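\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\operatorname{D}_{\mathrm{KL}}}
\newcommand{\Ent}{\operatorname{H}}
\renewcommand{\Pr}{\mb P}

\title{Ramsey thresholds for cliques of every size, and Folkman numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
R\"odl and Ruci\'nski proved that $\mb G(n,p)$ becomes $r$-Ramsey for $K_k$ at $p=n^{-2/(k+1)}$, up to constant factors depending on $k$ and $r$. We show that the dependence on $k$ can be removed altogether. This determines the threshold, up to a factor depending only on the number of colours, for every clique size $k=k(n)$.

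It follows that there is a $K_{k+1}$-free graph on $2^{O(k^2)}$ vertices in which every two-colouring of the edges has a monochromatic $K_k$. This improves the bound $2^{O(k^3)}$ of Balogh and Samotij on Folkman numbers. If the clique number may be $(1+\eps)k$, then $2^{O(k/\eps)}$ vertices suffice. We also show that the constant in the random Tur\'an theorem for $K_k$ tends to $1$ as $k\to\infty$. The proofs use relative entropy and conditioning, as does work of Kwan and Pham on lower tails.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

How dense must a random graph be before every colouring of its edges contains a monochromatic $K_k$? Write $G\to(H)_r$ if every $r$-colouring of the edges of $G$ has a monochromatic copy of $H$. For fixed $k\ge3$ and $r\ge2$, R\"odl and Ruci\'nski~\cite{RR93,RR95} found constants $c,C>0$, depending on $k$ and $r$, such that
\begin{equation}\label{eq:RR}
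\lim_{n\to\infty}\Pr[\mb G(n,p)\to(K_k)_r]=
\begin{cases}
0&\text{if }p\le cn^{-2/(k+1)},\\
1&\text{if }p\ge Cn^{-2/(k+1)}.
\end{cases}
\end{equation}
The exponent marks the point at which copies of $K_k$ begin to outnumber edges.

Once $k$ may grow with $n$, everything depends on the constants. For instance, if $C$ is exponential in $k$, then the second line of \eqref{eq:RR} is vacuous unless $k=O(\sqrt{\log n})$, although a dense random graph has cliques of order $\log n$. The dependence of $C$ on $k$ has been studied mainly for its application to Folkman numbers, by R\"odl, Ruci\'nski and Schacht~\cite{RRSa,RRSb} and by Balogh and Samotij~\cite{BS20}. The last two of these papers use hypergraph containers, as does the short proof of \eqref{eq:RR} by Nenadov and Steger~\cite{NS16}. The strongest of the resulting bounds corresponds to a constant $C$ that is a power of the Ramsey number of $K_k$, and hence exponential in $k$.

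Our first result is that the constants need not depend on $k$ at all.

\begin{theorem}\label{thm:threshold}
There is an absolute constant $c>0$ such that, for every fixed $r\ge2$, statement \eqref{eq:RR} holds with this $c$ and with $C=2r^{120r+1}$, for every function $k=k(n)\ge3$.
\end{theorem}

We describe the consequences for Folkman numbers in Section~\ref{subsec:folkman}, and an analogous result for Tur\'an's theorem in Section~\ref{subsec:turan}. The general theorem behind our Ramsey results appears in Section~\ref{subsec:general}. Throughout, $N=\binom n2$, and $R(H;r)$ is the least $R$ with $K_R\to(H)_r$. We abbreviate $R(K_k;r)$ to $R(k;r)$, and recall that $R(k;r)\le r^{rk}$.

\subsection{Folkman numbers}\label{subsec:folkman}
For $\ell>k$, let $F(k,\ell;r)$ be the least number of vertices in a $K_\ell$-free graph $G$ with $G\to(K_k)_r$. The \emph{Folkman number} is $F(k;r)=F(k,k+1;r)$. Its finiteness was proved by Folkman~\cite{Fol70} for $r=2$ and by Ne\v set\v ril and R\"odl~\cite{NR76} in general, with tower-type bounds.

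Random graphs brought this down first to a doubly exponential bound~\cite{RRSa}, and then to $\exp(O(k^4\log k+k^3r\log r))$ in~\cite{RRSb}. The best previous bound that we know of is due to Balogh and Samotij~\cite{BS20}:
\[
F(k;r)\le\big(O(rk)\cdot R(k;r)\big)^{21k^2}\le\exp(O(k^3r\log r)).
\]
We remove a factor of $k$ from the exponent, and interpolate all the way down to a polynomial in the Ramsey number.

\begin{theorem}\label{thm:folkman}
For all $k\ge3$, $r\ge2$ and $1\le t\le k$, we have
\[
F(k,k+t;r)\le R(k;r)^{200k/t}.
\]
In particular, $F(k;r)\le\exp(200k^2r\log r)$.
\end{theorem}

For two colours and fixed $\eps>0$, Theorem~\ref{thm:folkman} gives $F(k,\lceil(1+\eps)k\rceil;2)=2^{\Theta(k)}$, the lower bound being $R(k;2)$. An exponential bound was obtained in~\cite{RRSb} when the forbidden clique is several times larger than $K_k$.

\begin{remark}\label{rem:barrier}
It has been conjectured that $F(k;2)\le2^{O(k)}$ (see~\cite{CFS15}), and we do not prove this. In fact, $k^2$ is the natural limit for constructions based on $\mb G(n,p)$. Suppose $\mb G(n,p)\to(K_k)_2$ with probability at least $1/2$. Colouring at random shows that the expected number of copies of $K_k$ is at least $2^{\binom k2-2}$. Hence $p^k\ge n^{-3}$, and the expected number of copies of $K_{k+1}$ is at least $2^{\binom k2-2}n^{-4}$. This exceeds $n^2$ unless $n\ge2^{\Omega(k^2)}$.
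\end{remark}

\subsection{Tur\'an's theorem}\label{subsec:turan}
Conlon and Gowers~\cite{CG16} and Schacht~\cite{Sch16} proved that Tur\'an's theorem for a fixed clique $K_k$ holds approximately in $\mb G(n,p)$ once $p\ge Cn^{-2/(k+1)}$, where $C$ depends on $k$ and on the accuracy required. Here we can say more than that $C$ is bounded in $k$.

\begin{theorem}\label{thm:turan}
For every $\eps\in(0,1)$ there is $K>0$ such that the following holds for all $k\ge3$ and all $n$. If $(k^K/n)^{2/(k+1)}\le p<1$, then with probability at least $1-\exp(-k^{-K}pN)$, every $K_k$-free subgraph of $\mb G(n,p)$ has at most
\[
\Big(1-\frac{1-\eps}{k-1}\Big)pN
\]
edges.
\end{theorem}

So one may take $C=1+O_\eps(\log k/k)$, and the constant $1$ cannot be lowered. Indeed, if $p\le n^{-2/(k+1)}$, then the expected number of copies of $K_k$ is at most $2pN/k!$. For large $k$, deleting an edge from each copy therefore typically removes far fewer than $pN/k$ edges. For $p=1/2$, Theorem~\ref{thm:turan} covers all $k\le2\log_2n-O_\eps(\log\log n)$, while the clique number itself is typically less than $2\log_2n$.

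\subsection{A theorem for general graphs}\label{subsec:general}
For a graph $H$ with at least two edges, let $m_2(H)$ be the maximum of $(e(F)-1)/(v(F)-2)$ over subgraphs $F$ with at least three vertices. Thus $m_2(K_k)=(k+1)/2$. Write $G\to_{\mathrm{ind}}(H)_r$ if every $r$-colouring of the edges of $G$ has a monochromatic copy of $H$ that is induced in $G$.

\begin{theorem}\label{thm:general}
Let $H$ be a graph with $v$ vertices and at least two edges, let $r\ge2$ and $p\in(0,1)$, and put $d=m_2(H)$ and $R=R(H;r)$.
\begin{enumerate}
\item If $n\ge R^{60}(2r/p)^d$, then $\Pr[\mb G(n,p)\not\to(H)_r]<\exp(-R^{-28}pN)$.
\item If $p\le1/4$ and $n\ge R^{60}(2r/p)^de^{2pv}$, then $\Pr[\mb G(n,p)\not\to_{\mathrm{ind}}(H)_r]<\exp(-R^{-28}pN)$.
\end{enumerate}
\end{theorem}

The point is that $R$ appears only as a factor in the number of vertices, with an exponent that does not depend on $H$. We have not tried to optimise the numerical constants.

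Let $R_{\mathrm{ind}}(H;r)$ be the least order of a graph $G$ with $G\to_{\mathrm{ind}}(H)_r$. Taking $p=d/(4v)$ in part (2), and using $1/2\le d\le v$ and $8\sqrt e<14$, gives the following.

\begin{corollary}\label{cor:induced}
In the notation of Theorem~\ref{thm:general}, $R_{\mathrm{ind}}(H;r)\le R(H;r)^{60}(14rv/d)^d$.
\end{corollary}

\begin{remark}
The right-hand side is always at most $r^{O(rv)}$. That bound is not new: it is the theorem of Arag\~ao, Campos, Dahia, Filipe and Marciano~\cite{ACDFM}, which confirmed a conjecture of Erd\H os. For sparse $H$, the corollary gives more. If $H$ has $h$ edges and no isolated vertices, then $d\le\sqrt h+2$ and $R(H;2)\le2^{O(\sqrt h)}$ by~\cite{Sud11}, so $R_{\mathrm{ind}}(H;2)\le2^{O(\sqrt h\log h)}$. If $H$ has maximum degree $\Delta$, then $d\le\Delta/2+1$ and $R(H;r)=O_{\Delta,r}(v)$ by~\cite{CRST83}, so $R_{\mathrm{ind}}(H;r)=O_{\Delta,r}(v^{\Delta/2+61})$. This may be compared with the exponent $2\Delta+8$ of Conlon, Fox and Zhao~\cite{CFZ14}.
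\end{remark}

\subsection{Further directions}
The main remaining question is whether $F(k;2)$ is exponential in $k$. By Remark~\ref{rem:barrier}, this seems to call for a structured host graph. It would also be interesting to know whether the best constants in \eqref{eq:RR} converge to a common limit as $k\to\infty$, as they do for the Tur\'an problem.

\subsection{Organisation of the paper}
Section~\ref{sec:overview} explains the method and where it comes from. Its two ingredients are proved in Sections~\ref{sec:window} and~\ref{sec:poisson}. We combine them in Section~\ref{sec:ramsey} to prove Theorems~\ref{thm:general} and~\ref{thm:folkman} and the second line of \eqref{eq:RR}, and in Section~\ref{sec:turan} to prove Theorem~\ref{thm:turan}. Section~\ref{sec:zero} finishes the proof of Theorem~\ref{thm:threshold}.

\subsection{Notation}
Logarithms are natural unless a base is shown, and $[n]=\{1,\dots,n\}$. A \emph{pair} is a two-element set of vertices. We write $\Ent$ for entropy, $\KL$ for relative entropy, and $\mc L(X)$ for the law of $X$.

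\section{Overview of proof ideas}\label{sec:overview}

\subsection{Paying for each batch}
Kwan and Pham~\cite{KP26} estimate lower-tail probabilities by writing them as relative entropies and splitting the entropy into two costs. First they condition on a small part of the random set, following Kozma and Samotij~\cite{KS23}, and pay for the resulting change in the marginals. Then they reveal the rest in batches. Each batch pays a Poisson-type cost for avoiding the forbidden configurations, and this cost can be computed from the marginals alone. Their hypergraphs have bounded uniformity, and they do not consider Ramsey properties.

We also use relative entropy and conditioning, revealing in batches a random graph \emph{together with a colouring} that has no monochromatic $H$. The colouring carries at most $\log r$ units of entropy per edge, so the total budget is $O(p\log r)$ per pair. If the graph is not too unlikely, then its edge marginals stay close to $p$. Ramsey's theorem then forces every batch to pay a Poisson cost of at least $R^{-O(1)}p$ per pair. Moreover, these costs accumulate: whatever one batch pays per pair is added to the cost of every later pair. After $R^{O(1)}$ batches the budget is exhausted.

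\subsection{Batches of vertices}
The relevant probabilities are on the scale $\exp(-R^{-O(1)}pN)$, so any sample that we reveal should have relative size $R^{-O(1)}$. Container fingerprints, and the conditioning in~\cite{KS23,KP26}, are samples of \emph{edges}. A copy of $K_k$ survives such sampling with probability $R^{-\Theta(k^2)}$, which is equivalent to losing a power of $R$ in $p$.

Our batches are instead sets of \emph{vertices}, which we call windows. A copy of $K_k$ lies in a window with probability $R^{-\Theta(k)}$. Since $R\le r^{rk}$, this is equivalent to losing only a constant factor in $p$. As whole copies fit inside one window, Suen's inequality supplies the Poisson cost, whereas~\cite{KP26} uses moment calculations.

The device of revealing all pairs at the first $j$ vertices, and comparing conditional entropies by symmetry as $j$ varies, is due to Kozma, Meyerovitch, Peled and Samotij~\cite{KMPS24}, who used it for random metric spaces. Vertex exposure also plays a central role in~\cite{ACDFM}, in a container argument. Our deduction of Folkman bounds from Harris' inequality follows~\cite{RRSb}.

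\section{Finding a cheap window}\label{sec:window}

\subsection{Preliminaries}
We use the following standard properties of relative entropy (see~\cite{CT06}).

\begin{fact}\label{fact:KL}
Let all spaces be finite.
\begin{enumerate}
\item If $\mu(\mc A)=1$, then $\KL(\mu\,\|\,\nu)\ge-\log\nu(\mc A)$, with equality when $\mu=\nu(\,\cdot\mid\mc A)$.
\item For any distributions $\nu_0$ and $\nu$,
\[
\KL\big(\mc L(X_0,X_1,\dots,X_L)\,\|\,\nu_0\otimes\nu^{\otimes L}\big)\ge\sum_{i=1}^L\mb E\,\KL\big(\mc L(X_i\mid X_0)\,\|\,\nu\big).
\]
\end{enumerate}
\end{fact}

Let $i_p(x)$ be the relative entropy of $\operatorname{Bernoulli}(x)$ from $\operatorname{Bernoulli}(p)$. Since $i_p(p)=i_p'(p)=0$ and $i_p''(x)\ge1/x$, we have
\begin{equation}\label{eq:ip}
i_p(x)\ge\frac{(x-p)^2}{2\max(x,p)}.
\end{equation}

A \emph{coloured graph} is a map $\chi$ that assigns to each pair $e$ a \emph{state} $\chi_e\in\{0,1,\dots,r\}$. Its \emph{underlying graph} consists of the pairs with nonzero state. Given an array $\vec q=(q_e)$ of distributions on $\{0,\dots,r\}$, indexed by the pairs in $[m]$, let $\Pr_{\vec q}$ be the corresponding product measure on coloured graphs.

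\subsection{The window lemma}

\begin{lemma}\label{lem:window}
Let $r\ge2$, $p\in(0,1)$ and $\delta\in(0,1]$, and suppose that
\[
0<\eta\le\frac{\delta^2}{64\log(er)},\qquad 2\le m\le\eta^2n.
\]
Let $\mc B$ be a family of coloured graphs on $[n]$ that is closed under relabelling vertices. Let $\mc B_m$ consist of the coloured graphs on $[m]$ that are isomorphic to the restriction of a member of $\mc B$ to some $m$-set.

Suppose that, with probability at least $\exp(-\eta pN)$, the graph $\mb G(n,p)$ underlies some member of $\mc B$. Then there is a random array $\vec q$ with the following properties.
\begin{enumerate}
\item $\mb E|1-q_e(0)-p|\le\delta p$ for every pair $e$ in $[m]$.
\item $\mb E[-\log\Pr_{\vec q}(\mc B_m)]\le\delta pm^2$.
\item If every member of $\mc B$ has at least $\rho N$ pairs in state $1$, then $\mb Eq_e(1)\ge\rho$ for every $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
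Let $G$ be a sample from $\mb G(n,p)$ conditioned to underlie a member of $\mc B$. Given $G$, let $\chi$ be a uniformly random such member. The law of $\chi$ is invariant under relabelling. Put $\lambda=\log(er)$ and $\pi=(1-p,p/r,\dots,p/r)$. Let $\mc F_j$ record the states of all pairs that meet $[j]$.

\medskip\noindent\textit{Step 1: The budget.}
By Fact~\ref{fact:KL}(1),
\begin{equation}\label{eq:Gcost}
\KL(\mc L(G)\,\|\,\mb G(n,p))\le\eta pN.
\end{equation}
Let $\bar p$ be the probability that a given pair is an edge of $G$. Fact~\ref{fact:KL}(2) gives $i_p(\bar p)\le\eta p<p/4$, so $\bar p\le2p$ by \eqref{eq:ip}.

Any distribution on the $r$-colourings of $s$ given edges has relative entropy at most $s\log r$ from the uniform one. So, by the chain rule,
\begin{equation}\label{eq:budget}
\KL(\mc L(\chi)\,\|\,\pi^{\otimes N})\le\eta pN+2pN\log r\le2\lambda pN.
\end{equation}
For a pair $e$ disjoint from $[j]$, define
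\[
\varphi_j=\mb E\,\KL(\mc L(\chi_e\mid\mc F_j)\,\|\,\pi)=\mb E[-\log\pi(\chi_e)]-\Ent[\chi_e\mid\mc F_j].
\]
By symmetry, this does not depend on $e$. It is nonnegative and nondecreasing in $j$. If $j\le n/4$, then at least $N/2$ pairs are disjoint from $[j]$. Hence Fact~\ref{fact:KL}(2) and \eqref{eq:budget} give $\varphi_j\le4\lambda p$ for such $j$.

\medskip\noindent\textit{Step 2: Choosing the window.}
Let $T=\lfloor\eta n/m\rfloor\ge1/(2\eta)$, and note that $Tm\le\eta n\le n/4$. By Step~1, there is $j\in\{0,m,\dots,(T-1)m\}$ with
\begin{equation}\label{eq:increment}
\varphi_{j+m}-\varphi_j\le4\lambda p/T\le8\eta\lambda p.
\end{equation}
Let $U=\{j+1,\dots,j+m\}$, and identify $U$ with $[m]$. For each pair $e\subseteq U$, let $q_e=\mc L(\chi_e\mid\mc F_j)$. Property (3) holds because $\mb Eq_e(1)=\Pr[\chi_e=1]$ is the expected proportion of pairs in state $1$.

\medskip\noindent\textit{Step 3: The cost of the window.}
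Order the pairs in $U$ arbitrarily. By the chain rule,
\begin{equation}\label{eq:TC}
\mb E\,\KL\big(\mc L(\chi|_U\mid\mc F_j)\,\|\,\Pr_{\vec q}\big)=\sum_{e\subseteq U}\Big(\Ent[\chi_e\mid\mc F_j]-\Ent[\chi_e\mid\mc F_j,(\chi_f)_{f<e}]\Big).
\end{equation}
In the last entropy, every pair on which we condition meets $[j+m]\setminus e$. Conditioning on \emph{all} pairs that meet this set can only decrease the entropy. The set has $j+m-2$ vertices and is disjoint from $e$. So, by symmetry, each summand is at most $\varphi_{j+m-2}-\varphi_j$.

By \eqref{eq:increment}, the quantity in \eqref{eq:TC} is therefore at most $4\eta\lambda pm^2\le\delta pm^2$. Since $\chi|_U$ always lies in $\mc B_m$, Fact~\ref{fact:KL}(1) gives property (2).

\medskip\noindent\textit{Step 4: The edge marginals.}
Consider the random vector that records $\chi_f$ for each pair $f$ meeting $[j]$, and records only whether $f\in G$ for each other pair. Compare it with the product measure having factors $\pi$ and $\operatorname{Bernoulli}(p)$, respectively. The expected number of edges meeting $[j]$ is at most $2pjn\le5\eta pN$. As in Step~1, the relative entropy is thus at most
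\[
\eta pN+5\eta pN\log r\le5\eta\lambda pN.
\]
Write $x_e=1-q_e(0)=\Pr[e\in G\mid\mc F_j]$. Fact~\ref{fact:KL}(2) and symmetry give $\mb E\,i_p(x_e)\le10\eta\lambda p$. Finally, by \eqref{eq:ip} and the Cauchy--Schwarz inequality,
\[
(\mb E|x_e-p|)^2\le2\,\mb E[i_p(x_e)]\cdot\mb E[x_e+p]\le60\eta\lambda p^2\le\delta^2p^2.
\]
This is property (1).
\end{proof}

\section{The Poisson cost}\label{sec:poisson}

We use Janson's form of Suen's inequality~\cite[Theorem~3]{Jan98}. Consider finitely many events $E_i$ with a dependency graph $\sim$, meaning that two disjoint subfamilies with no edge between them are independent. Put
\[
\mu=\sum_i\Pr[E_i],\qquad\Delta_*=\sum_{\{i,j\}:i\sim j}\Pr[E_i\cap E_j],\qquad\delta_*=\max_i\sum_{j\sim i}\Pr[E_j].
\]
Then
\begin{equation}\label{eq:suen}
\Pr[\text{no }E_i\text{ occurs}]\le\exp\bigg(-\min\Big(\frac{\mu^2}{8\Delta_*},\frac{\mu}{6\delta_*},\frac\mu2\Big)\bigg).
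\end{equation}

\begin{lemma}\label{lem:poisson}
Fix a product measure on coloured graphs on $[m]$, and a finite nonempty index set $\mc I$. For each $\alpha\in\mc I$, let $V_\alpha\subseteq[m]$ have size at least $2$, and let $E_\alpha$ be an event of positive probability determined by the pairs in $V_\alpha$. Suppose that $A,B,D,\Lambda\ge1$ satisfy $m\ge2B\Lambda$, and that for all $\alpha\in\mc I$ and $s\ge2$:
\begin{enumerate}
\item at most $D(B/m)^s|\mc I|$ indices $\beta$ have $|V_\alpha\cap V_\beta|=s$;
\item each such $\beta$ (possibly $\beta=\alpha$) satisfies $\Pr[E_\alpha\cap E_\beta]\le A\Lambda^{s-2}\Pr[E_\alpha]\Pr[E_\beta]$.
\end{enumerate}
Then the probability that no $E_\alpha$ occurs is at most $\exp(-m^2/(12DAB^2))$.
\end{lemma}

\begin{proof}
List each event $E_\alpha$ exactly $\lfloor L/\Pr[E_\alpha]\rfloor$ times, where $L\to\infty$ with everything else fixed. Join two entries of the list if their vertex sets share at least two vertices. This is a dependency graph.

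The copies of each $E_\alpha$ contribute $(1+o(1))L$ to $\mu$, so $\mu\to\infty$. Summing geometric series of ratio at most $1/2$, we get
\[
\frac{2\Delta_*}{\mu^2}\le(1+o(1))\sum_{s\ge2}D\Big(\frac Bm\Big)^sA\Lambda^{s-2}\le(1+o(1))\frac{2DAB^2}{m^2},
\qquad
\frac{\delta_*}\mu\le(1+o(1))\frac{2DB^2}{m^2}.
\]
Now apply \eqref{eq:suen} and let $L\to\infty$.
\end{proof}

\section{Ramsey properties}\label{sec:ramsey}

\subsection{General graphs}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We prove both parts together. Let $\Lambda=(2r/p)^d$ in part (1), and $\Lambda=(2r/p)^de^{2pv}$ in part (2). In both cases $n\ge R^{60}\Lambda$. Note that $R\ge v\ge3$. Also $r<\binom R2$, since otherwise the edges of $K_R$ could all receive different colours. In particular, $\log(er)\le r\le R^2$.

\medskip\noindent\textit{Step 1: Passing to a window.}
Let $\mc B$ be the family of coloured graphs on $[n]$ with no monochromatic copy of $H$ in the underlying graph. In part (2), we forbid only induced monochromatic copies. Members of $\mc B_m$ have no such copy either. Set
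\[
\delta=R^{-11},\qquad\eta=R^{-28},\qquad m=\lfloor\eta^2n\rfloor.
\]
Then $\eta\le\delta^2/(64\log(er))$ and $m\ge2R^2\Lambda$. If the conclusion of the theorem fails, then Lemma~\ref{lem:window} provides a random array $\vec q$.

Call a pair $e$ \emph{good} if $p/2\le1-q_e(0)\le3p/2$. By Lemma~\ref{lem:window}(1), each pair fails to be good with probability at most $2\delta$. So, with probability at least $1/2$, the proportion of pairs that are not good is at most $4\delta\le R^{-2}$. Fix such an outcome of $\vec q$. We will show that
\begin{equation}\label{eq:ramseycost}
-\log\Pr_{\vec q}(\mc B_m)\ge\frac{pm^2}{96R^6}.
\end{equation}
This contradicts Lemma~\ref{lem:window}(2), because $1/(192R^6)>R^{-11}$.

\medskip\noindent\textit{Step 2: Applying Ramsey's theorem.}
For each good pair $e$, choose a colour $c(e)\in[r]$ with $q_e(c(e))\ge p/(2r)$. Let $\mc I$ be the family of $R$-subsets of $[m]$ in which all pairs are good. By a union bound, $\mc I$ contains at least half of all $R$-subsets.

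Each $\alpha\in\mc I$ contains a copy $H_\alpha$ of $H$ on which $c$ is constant. Let $V_\alpha$ be its vertex set. Let $E_\alpha$ be the event that every edge $e$ of $H_\alpha$ has state $c(e)$. In part (2), we also require that all other pairs in $V_\alpha$ have state $0$. No member of $\mc B_m$ satisfies any $E_\alpha$.

\medskip\noindent\textit{Step 3: Overlaps.}
A given $s$-set lies in at most a $2(R/m)^s$ proportion of the members of $\mc I$, and $V_\alpha$ has at most $R^s$ subsets of size $s$. So condition (1) of Lemma~\ref{lem:poisson} holds with $D=2$ and $B=R^2$.

Now suppose that $|V_\alpha\cap V_\beta|=s\ge2$. If $E_\alpha$ and $E_\beta$ are incompatible, there is nothing to check. Otherwise, $\Pr[E_\alpha\cap E_\beta]/(\Pr[E_\alpha]\Pr[E_\beta])$ is a product over the pairs constrained by both events, each factor being the reciprocal of the probability of the required state.

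By the definition of $d$, there are at most $1+d(s-2)$ common edges, and each contributes at most $2r/p$. In part (2), there are also at most $\binom s2\le1+v(s-2)$ common non-edges. Each of these contributes at most $(1-3p/2)^{-1}\le e^{2p}\le2$, as $p\le1/4$. So condition (2) holds with $A=4r/p$ and our choice of $\Lambda$.

Lemma~\ref{lem:poisson} now gives $-\log\Pr_{\vec q}(\mc B_m)\ge pm^2/(96rR^4)$, which implies \eqref{eq:ramseycost}.
\end{proof}

\subsection{Cliques}
In this subsection $R=R(k;r)$ and $d=(k+1)/2$.

\begin{proof}[Proof of the second line of \eqref{eq:RR} in Theorem~\ref{thm:threshold}]
Since $R\le r^{rk}$, we have $2rR^{60/d}\le2r^{120r+1}=C$. So $p\ge Cn^{-1/d}$ implies $n\ge R^{60}(2r/p)^d$. If $p=1$ we are done, as $n\ge R$. Otherwise Theorem~\ref{thm:general}(1) applies. Moreover $pn\ge R^{60}$, so the failure probability is at most $\exp(-(n-1)/2)$.
\end{proof}

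\begin{proof}[Proof of Theorem~\ref{thm:folkman}]
For $k\ge3$ we have $k(k+1)/6+1\le\binom k2$, so a uniformly random colouring shows that $R\ge r^{(k+1)/6}$. Hence $(2r)^d\le R^6$.

Let $\ell=k+t$ and $n=\lfloor R^{200k/t}\rfloor$. Since $200k\ge150(k+1)$ and $t\le k$, we have
\begin{equation}\label{eq:nbig}
n\ge R^{66+80(k+1)/t}.
\end{equation}
Define $p$ by $np^d=R^{66}$. Then $p^d\le R^{-80}\le2^{-d}$, so $p\le1/2$. Also $n\ge R^{60}(2r/p)^d$, so Theorem~\ref{thm:general}(1) gives
\begin{equation}\label{eq:notramsey}
\Pr[\mb G(n,p)\not\to(K_k)_r]<\exp(-R^{-28}pN).
\end{equation}

On the other hand, \eqref{eq:nbig} gives
\[
np^{(\ell+1)/2}=R^{66}(R^{66}/n)^{t/(k+1)}\le R^{-14}.
\]
We have $\binom\ell2-1=(\ell-2)(\ell+1)/2$ and $\ell\ge4$. So, by Harris' inequality~\cite{Har60},
\[
-\log\Pr[\mb G(n,p)\text{ is }K_\ell\text{-free}]\le2\binom n\ell p^{\binom\ell2}\le pN\big(np^{(\ell+1)/2}\big)^{\ell-2}\le R^{-28}pN.
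\]
Comparing this with \eqref{eq:notramsey}, some $K_\ell$-free graph $G$ on $n$ vertices satisfies $G\to(K_k)_r$.
\end{proof}

\section{Tur\'an's theorem}\label{sec:turan}

In the last section we lost a factor of $2r$ on each edge. To obtain the constant $1$ in Theorem~\ref{thm:turan}, we may only lose a constant factor on each \emph{vertex}. The following weighted form of Tur\'an's theorem achieves this.

\begin{lemma}\label{lem:weighted}
Let $\theta\in(0,1/2)$, $k\ge3$ and $M\ge4k/\theta^2$. Give each pair in an $M$-set a weight $W(x,y)\in[0,1]$, with average at most $(1-2\theta)/(k-1)$. Then there are distinct vertices $x_1,\dots,x_k$ such that
\[
\prod_{i<j}\big(1-W(x_i,x_j)\big)\ge\theta/2\qquad\text{for each }j\in[k],
\]
where the product is over $i$ only.
\end{lemma}

\begin{proof}
Start with $S$ equal to the whole set. While some $x\in S$ has total weight more than $(1-\theta)|S|/(k-1)$ to the rest of $S$, delete $x$ from $S$. Comparing the deleted weight with the total weight, the final set satisfies
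\[
(1-\theta)\bigg(\binom{M+1}2-\binom{|S|+1}2\bigg)\le(1-2\theta)\binom M2.
\]
Hence $\binom{|S|+1}2\ge\theta\binom M2$, and so $|S|\ge\theta(M-1)-1\ge2k/\theta$.

Suppose that $x_1,\dots,x_{j-1}\in S$ have been chosen, where $j\le k$. Summing over the other vertices $y\in S$, we get
\[
\sum_y\prod_{i<j}(1-W(x_i,y))\ge\sum_y\Big(1-\sum_{i<j}W(x_i,y)\Big)\ge|S|-k-(1-\theta)|S|\ge\theta|S|/2.
\]
So some $y$ can serve as $x_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turan}]
Let $d=(k+1)/2$, and set
\[
\theta=\frac\eps8,\qquad M=\Big\lceil\frac{4k}{\theta^2}\Big\rceil,\qquad\delta=\frac{\theta^3}{25k^2M^2},\qquad\eta=\frac{\delta^2}{128},\qquad m=\lfloor\eta^2n\rfloor.
\]
The quantities $M$, $1/\theta$ and $1/\eta$ are all at most $k^{O_\eps(1)}$, and $n\ge k^Kp^{-d}$. So we can choose $K=K(\eps)$ to ensure that $\eta\ge k^{-K}$ and $m\ge4kMp^{-d}/\theta$.

\medskip\noindent\textit{Step 1: Passing to a window.}
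Take $r=2$ and $\rho=(1-(1-\eps)/(k-1))p$. Let $\mc B$ consist of the coloured graphs in which the pairs in state $1$ form a $K_k$-free graph with more than $\rho N$ edges. If the theorem fails, then Lemma~\ref{lem:window} provides a random array $\vec q$.

Define $W_e=\max(0,1-q_e(1)/p)$. Since $q_e(1)\le1-q_e(0)$, we have
\[
W_e\le1-q_e(1)/p+|1-q_e(0)-p|/p.
\]
So properties (1) and (3) of Lemma~\ref{lem:window} give
\[
\mb EW_e\le\frac{1-\eps}{k-1}+\delta\le\frac{1-4\theta}{k-1}.
\]
Call an $M$-subset of $[m]$ \emph{light} if the average of $W$ over its pairs is at most $(1-2\theta)/(k-1)$. By Markov's inequality, each $M$-set is light with probability at least $2\theta$. Hence, with probability at least $\theta$, at least a $\theta$ proportion of the $M$-sets are light. Fix such an outcome of $\vec q$, and let $\mc I$ be the family of light sets.

\medskip\noindent\textit{Step 2: The Poisson cost.}
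For $\alpha\in\mc I$, let $V_\alpha\subseteq\alpha$ be a $k$-set given by Lemma~\ref{lem:weighted}. Let $E_\alpha$ be the event that all pairs in $V_\alpha$ have state $1$. No member of $\mc B_m$ satisfies any $E_\alpha$. As in Section~\ref{sec:ramsey}, condition (1) of Lemma~\ref{lem:poisson} holds with $D=1/\theta$ and $B=kM$.

Consider $S\subseteq V_\alpha$ with $|S|=s\ge2$, and group the pairs in $S$ by their later vertex in the order from Lemma~\ref{lem:weighted}. Since $q_e(1)\ge p(1-W_e)$, we obtain
\[
\prod_{e\subseteq S}\frac1{q_e(1)}\le p^{-\binom s2}\Big(\frac2\theta\Big)^{s-1}\le\frac2{\theta p}\Big(\frac2{\theta p^d}\Big)^{s-2}.
\]
So condition (2) holds with $A=2/(\theta p)$ and $\Lambda=2p^{-d}/\theta$, and we have $m\ge2B\Lambda$. Lemma~\ref{lem:poisson} gives
\[
-\log\Pr_{\vec q}(\mc B_m)\ge\frac{\theta^2pm^2}{24k^2M^2}.
\]
This holds with probability at least $\theta$, which contradicts Lemma~\ref{lem:window}(2) by the choice of $\delta$.
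\end{proof}

\section{Colourings below the threshold}\label{sec:zero}

It remains to prove the first line of \eqref{eq:RR} uniformly in $k$. It is enough to use two colours. The finitely many cases $k\le9$ are covered by~\cite{RR93}, so the following proposition completes the proof of Theorem~\ref{thm:threshold}. Its proof is an exploration argument of the kind used in~\cite{NS16}.

\begin{proposition}
If $k=k(n)\ge10$ and $p\le n^{-2/(k+1)}$, then $\Pr[\mb G(n,p)\to(K_k)_2]\to0$.
\end{proposition}

\begin{proof}
By monotonicity, we may assume that $p=n^{-2/(k+1)}$. Put $h=\binom k2$ and $L=\log n$, so that $n^{k-2}p^{h-1}=1$. In this proof, a \emph{clique} is a copy of $K_k$ in $G\sim\mb G(n,p)$.

If $k\ge3\sqrt L$, then $h\ge4L$. The expected number of monochromatic cliques in a uniformly random colouring is then at most $2n^22^{-h}=o(1)$, and we are done. So assume that $k<3\sqrt L$. In particular, $p\le\exp(-\sqrt L/2)$ for large $n$.

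\medskip\noindent\textit{Step 1: Clusters of cliques are small.}
Starting from any clique $Q_0$, we build a sequence of cliques as follows. Let $V$ be the set of vertices covered by $Q_0,\dots,Q_{i-1}$. An \emph{extension} is a clique with $s$ vertices in $V$, for some $2\le s\le k-1$. It is \emph{regular} if $s=2$ and these two vertices lie in a common earlier clique $Q_a$. The least such $a$ is its \emph{parent}.

If there is a regular extension, let $Q_i$ be one with the least possible parent. Otherwise let $Q_i$ be any extension, and stop if there is none. The parents of the regular steps form a nondecreasing sequence. Indeed, a later regular step with a smaller parent would already have been available at the earlier step.

Let $T=\lceil L\rceil$. We bound the expected number of sequences $Q_0,\dots,Q_T$ of cliques in which each $Q_i$ is an extension and the parents are nondecreasing. The clique $Q_0$ contributes a factor of at most $n^kp^h\le n^2$. Given which steps are regular, there are at most $\binom{2T}T\le4^T$ choices for the parents. For each step, we multiply the number of choices by the probability that the new edges are present.
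\begin{itemize}
\item A regular step with a given parent contributes at most
\[
h\binom n{k-2}p^{h-1}\le h/(k-2)!<1/800.
\]
\item An irregular step with $s=2$ has $h$ new edges. It contributes at most $(kT)^2n^{k-2}p^h=(kT)^2p=o(1)$.
\item The steps with $3\le s\le k-1$ contribute a total of at most
\[
\sum_s(kT)^sn^{k-s}p^{h-\binom s2}=\sum_s(kT)^sn^{-(k-s)(s-2)/(k+1)}\le k(kT)^kn^{-1/2}=o(1).
\]
\end{itemize}
So the expected number of sequences is at most $n^2(4/500)^T=o(1)$.

Thus, with probability $1-o(1)$, every exploration stops with $|V|\le kT\le L^2$. When it stops, every clique with two vertices in $V$ lies inside $V$. Define a \emph{cluster} to be a connected component of the graph on cliques in which two cliques are adjacent if they share an edge. We have shown that every cluster spans at most $L^2$ vertices.

\medskip\noindent\textit{Step 2: Colouring the clusters.}
A graph on $w$ vertices with minimum degree at least $(k-1)^2$ has at least $w(k-1)^2/2$ edges. For $w\le L^2$ we have $w^2p\le\sqrt p$. So the probability that $G$ has such a subgraph with $w\le L^2$ is at most
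\[
\sum_{w\le L^2}n^w(w^2p)^{w(k-1)^2/2}\le\sum_{w\ge1}\big(np^{(k-1)^2/4}\big)^w\le\sum_{w\ge1}n^{-2w}=o(1).
\]
Hence, with probability $1-o(1)$, the union of the cliques in each cluster has a homomorphism to $K_{(k-1)^2}$.

Colour $K_{(k-1)^2}$ with $k-1$ disjoint red copies of $K_{k-1}$ and all other edges blue. This has no monochromatic $K_k$, and neither does its pullback to a cluster. Different clusters are edge-disjoint, so we may colour them separately and colour the remaining edges of $G$ arbitrarily. No clique of $G$ is then monochromatic.
\end{proof}

\end{document}
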